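\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Cs}{$C^*$-algebra}
\newcommand{\sh}{$^*$-ho\-mo\-mor\-phism}
\newcommand{\SIo}{\textup{(SI$_0$)}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Property (SI) and arbitrary trace simplices]{Property (SI) and
absorption of the Jiang--Su algebra for arbitrary trace simplices}
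\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital separable \Cs{} that has a tracial state and satisfies
property (SI) of Matui and Sato. We prove that $A$ absorbs the Jiang--Su
algebra if and only if each of its extremal tracial states generates a McDuff
II$_1$-factor. Kirchberg and R{\o}rdam proved this for simple $A$ whose
extremal traces form a compact space of finite dimension. We assume nothing
about the trace simplex, and $A$ need not be simple, nuclear or exact.

We also show that (SI) cannot be replaced by the absence of characters on the
trace-kernel ideal of the central sequence algebra, and that (SI) does not
follow from Jiang--Su absorption, even for simple exact \Cs s.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
Tensorial absorption of the Jiang--Su algebra $\cZ$, or $\cZ$-stability, is the
regularity hypothesis under which simple nuclear \Cs s are classified. It is
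the $C^*$-algebraic counterpart of the McDuff property of II$_1$-factors, and
each extremal tracial state on a $\cZ$-stable \Cs{} generates a McDuff factor.
Matui and Sato, \cite{MS}, discovered how to argue in the opposite direction.
They showed that unital separable simple nuclear \Cs s with strict comparison
satisfy a comparison property for central sequences, called (SI). When there
are only finitely many extremal traces, they used it to deduce $\cZ$-stability
from the McDuff property of the hyperfinite II$_1$-factor $\cR$.

Their theorem was extended by Kirchberg and R{\o}rdam, \cite{KR}, by Sato,
\cite{Sato}, and by Toms, White and Winter, \cite{TWW}, to the case where the
extreme boundary $\partial T(A)$ of the trace simplex is compact and finite
dimensional. The version of Kirchberg and R{\o}rdam, \cite[Theorem~7.8]{KR},
does not require nuclearity. It states that a unital, separable, simple, stably
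finite, non-elementary \Cs{} $A$ is $\cZ$-stable under four conditions: its
II$_1$-factor representations are McDuff, it has property (SI), the set
$\partial T(A)$ is closed, and $\partial T(A)$ has finite dimension.

For nuclear \Cs s, the conditions on the traces were relaxed by Zhang,
\cite{Zhang}, and by Lin, \cite{Lin}, and they were replaced with uniform
property $\Gamma$ in \cite{CETW}. This year the Toms--Winter conjecture was
settled: strict comparison implies $\cZ$-stability for all separable, simple,
nuclear, non-elementary \Cs s. This is due to Evington, Hua, Schafhauser, Seth,
Tikuisis and White, \cite{EHSSTW}, in combination with work of Thiel,
\cite{Thiel}. It is also proved in the preprints \cite{OA1,OA2}, the first of
which treats non-simple nuclear \Cs s under comparison and divisibility
hypotheses. All of these theorems assume nuclearity, so they do not contain the
theorem of Kirchberg and R{\o}rdam.

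We remove both conditions on the trace simplex from that theorem, and
simplicity as well. Our main result, Theorem~\ref{thm:main}, says that \emph{a
unital separable \Cs{} with a tracial state and with property (SI) is
$\cZ$-stable if and only if all its extremal tracial states generate McDuff
II$_1$-factors}. The proof is independent of \cite{EHSSTW,Thiel,OA1,OA2}. In
particular, it gives another proof that strict comparison implies
$\cZ$-stability in the unital, simple, stably finite, nuclear case.

The difficulty is to pass from central sequences in the individual factors to
central sequences that work for all traces at once. This is not possible in
general, since Toms, \cite{Toms}, has constructed a simple nuclear \Cs{}
without uniform property $\Gamma$. In \cite{KR} the passage is made with
partitions of unity on $\partial T(A)$, and (SI) is used only afterwards, to
lift the result to the central sequence algebra. We use (SI) for the passage
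itself. It lets us move an element of small rank, almost centrally, until it is
exactly orthogonal to finitely many given elements with respect to every trace.
Any number of local pieces can therefore be added without accumulating errors,
and no bound on the multiplicity of a covering is needed.

Several ingredients are borrowed. Building central sequences from small almost
central pieces goes back to Connes, \cite[Theorem~2.1]{Connes}, and Popa,
\cite{Popa}, and is also the strategy of \cite{EHSSTW}. Convex combinations of
order zero maps were obtained from the Hahn--Banach theorem in \cite{HKW}, and
uniform property $\Gamma$ was used to turn them into single order zero maps in
\cite{CETWW}. The final lifting is that of Matui and Sato.

The next section outlines the proof. In Section~\ref{sec:role} we examine the
one remaining hypothesis, (SI), and answer a question about it from \cite{KR}.

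\section{Preliminaries and outline}\label{sec:prelim}

\noindent
Throughout, $A$ is a unital separable \Cs{} whose set $T(A)$ of tracial states
is non-empty, and $\omega$ is a free ultrafilter on $\N$. We write $A_\omega$
for the norm ultrapower and $F(A)=A_\omega\cap A'$. A \emph{limit trace} on
$A_\omega$ is a trace $(a_n)\mapsto\lim_\omega\tau_n(a_n)$, where
$\tau_n\in T(A)$. Put $\|x\|_{p,\tau}=\tau(|x|^p)^{1/p}$, and let
$\|x\|_{p,\omega}$ be the supremum of these numbers over all limit traces. The
trace-kernel ideal and the tracial ultrapower are
$$J_A=\{x\in A_\omega:\|x\|_{2,\omega}=0\},\qquad A^\omega=A_\omega/J_A .$$
By \cite[Proposition~4.6]{KR}, $J_A$ is a $\sigma$-ideal: for each separable
sub-\Cs{} $B$ of $A_\omega$, some positive contraction in $J_A\cap B'$ acts as
a unit on $B\cap J_A$. Hence $F(A)$ maps onto $A^\omega\cap A'$, by
\cite[Proposition~4.5]{KR}. We shall use the $\ep$-test,
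\cite[Lemma~3.1]{KR}, to turn approximate solutions of countably many
conditions in an ultrapower into exact ones.

\begin{definition}\label{def:SI}
The \Cs{} $A$ has \emph{property} (SI) if, whenever $e,f\in F(A)$ are positive
contractions such that $e\in J_A$ and $\sup_n\|1-f^n\|_{2,\omega}<1$, some
$s\in F(A)$ satisfies $s^*s=e$ and $fs=s$.

It has \emph{property} \SIo{} if, for each positive contraction
$e\in J_A\cap F(A)$, some $s\in F(A)$ satisfies $s^*s=e$ and $es=0$.

It is \emph{fibrewise McDuff} if $\pi_\tau(A)''$ is a McDuff II$_1$-factor for
all $\tau\in\partial T(A)$, where $\pi_\tau$ is the GNS representation.
\end{definition}

\noindent
The first definition is \cite[Definition~2.6]{KR} without the requirement that
$A$ be simple. Property \SIo{} is its special case $f=1-e$, and it is all that
we need until the last step.

We adopt the following convention, which differs from that of \cite{KR}.
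\emph{The symbol $\|\cdot\|_p$ stands for $\|\cdot\|_{p,\tau}$. Unless $\tau$
has been fixed, a formula involving $\tau$ or $\|\cdot\|_p$ is asserted for
every $\tau\in T(A)$, with the same $\tau$ throughout the formula.} In
$A_\omega$ and $A^\omega$ it is asserted for every limit trace.

Order zero maps are always completely positive contractions. Order zero maps
on $M_k$ lift along quotient maps, \cite{Loring}, and they satisfy Kaplansky's
density theorem, \cite[Lemma~1.1]{HKW}. For $a\ge0$ we put
$d_\tau(a)=\lim_n\tau(a^{1/n})$.

Recall that if $h\colon\R\to\R$ is $1$-Lipschitz and $x,y$ are self-adjoint,
then
\begin{equation}\label{eq:lip}
\|h(x)a-ah(y)\|_2\le\|xa-ay\|_2
\end{equation}
for all $a$. This is the spectral theorem for left multiplication by $x$ and
right multiplication by $y$ on $L^2(A,\tau)$. For $X\in A$ and $\Lambda>0$,
define the \emph{truncation} $X^{[\Lambda]}=X\min(1,\Lambda/|X|)$. Then
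$\|X^{[\Lambda]}\|\le\Lambda$, and
$$|X-X^{[\Lambda]}|=(|X|-\Lambda)_+,\qquad
|(X-X^{[\Lambda]})^*|=(|X^*|-\Lambda)_+ .$$
Apply \eqref{eq:lip} to
$\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. For each unitary
$a$ and each $1$-Lipschitz function $h$ we get
\begin{equation}\label{eq:lip2}
\|[x,a]\|_2\le\sqrt2\,\|[X,a]\|_2,\qquad
x\in\big\{X^{[\Lambda]},\ X-X^{[\Lambda]},\ h(|X|)\big\}.
\end{equation}

The proof runs as follows. In Section~\ref{sec:convex} we find finitely many
order zero maps $M_k\to A$ that are almost unital and almost central \emph{on
average}, uniformly over the traces. In Section~\ref{sec:sums} we use \SIo{} to
make their matrix entries orthogonal, and we add them. The sum $X$ is almost
central and has $2$-norm close to $1$. It may, however, be concentrated on a
projection of very small trace, because \SIo{} does not tell us where the
entries are moved. What we do control is $X^*X$, which behaves like the unit
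when tested against any prescribed compact set.

In Section~\ref{sec:gamma} we therefore replace the large part of such a sum by
an absolute value. This gives self-adjoint elements that are spread evenly with
respect to any prescribed data. We use them as the steps of a random walk,
whose endpoint is no longer concentrated. A second walk then produces central
projections, that is, uniform property $\Gamma$. The main result follows in
Section~\ref{sec:main}.

\section{Convex combinations and the trace simplex}\label{sec:convex}

\noindent
In the lemma below, $\cX$ is either the set of order zero maps $M_k\to A$, for
a fixed $k$, or a closed ball around $0$ in $A_\sa$. A \emph{polynomial on
$\cX$} is a self-adjoint non-commutative $^*$-polynomial, with coefficients in
$A$, in the variables $x(e_{\alpha\beta})$, respectively $x$.

\begin{lemma}\label{lem:average}
Let $p_1,\dots,p_n$ be polynomials on $\cX$ such that
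$$\inf_{x\in\cX}\max_j\tau(p_j(x))\le0\quad\text{for each }
\tau\in\partial T(A).$$
Then for each $\gamma>0$ there are $x_1,\dots,x_m\in\cX$, with $m$ a power of
two, such that $\frac1m\sum_l\tau(p_j(x_l))<\gamma$ for all $j$ and all
$\tau\in T(A)$.
\end{lemma}

\begin{proof}
We shall twice use the following way of patching. Let $\sigma\in T(A)$, let
$z_1,\dots,z_r$ be central projections in $N=\pi_\sigma(A)''$ with sum $1$, and
let $x_1,\dots,x_r\in\cX$. By Kaplansky's theorem and lifting,
$\sum_iz_i\pi_\sigma(x_i)$ is a strong$^*$ limit of images of elements
$x^{(\nu)}\in\cX$. Hence
\begin{equation}\label{eq:patch}
\tau(p(x^{(\nu)}))\to\sum_i\tau(z_i\,p(x_i))
\end{equation}
for all polynomials $p$ and all bounded normal traces $\tau$ on $N$. Recall
that a trace on $A$ dominated by a multiple of $\sigma$ has the form
$\sigma(c\,\cdot\,)$, with $c\ge0$ central in $N$.

Let $p$ be a convex combination of the $p_j$, and put
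$V(\tau)=\inf_{x\in\cX}\tau(p(x))$. The function $V$ is upper semicontinuous on
$T(A)$, and we claim that it is convex. Let
$\sigma=\lambda\tau_1+(1-\lambda)\tau_2$ with $0<\lambda<1$, and let
$x_1,x_2\in\cX$. Let $z_1$ be the spectral projection for $(-\infty,0]$ of the
centre-valued trace of $p(x_1)-p(x_2)$ in $N$, and put $z_2=1-z_1$. Then
$$\tau_i\big(z_1p(x_1)+z_2p(x_2)\big)\le\tau_i(p(x_i)),\qquad i=1,2.$$
By \eqref{eq:patch},
$V(\sigma)\le\lambda\tau_1(p(x_1))+(1-\lambda)\tau_2(p(x_2))$, which proves the
claim. Bauer's maximum principle now shows that $V\le0$ on all of $T(A)$.

Suppose that the conclusion fails. Since dyadic weights are dense, the convex
hull of the tuples $(\tau\mapsto\tau(p_j(x)))_j$, $x\in\cX$, misses the open
convex set $\{(f_j):f_j<\gamma\text{ for all }j\}$ in $C(T(A),\R)^n$. A
separating functional is given by positive measures, which we normalize to
have total mass $1$. Their barycentres are positive traces
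$\tau_1,\dots,\tau_n$ such that $\sigma=\sum_j\tau_j$ is a state and
\begin{equation}\label{eq:separate}
\sum_j\tau_j(p_j(x))\ge\gamma,\qquad x\in\cX .
\end{equation}
Write $\tau_j=\sigma(c_j\,\cdot\,)$, where the $c_j$ are positive and central
with sum $1$. Approximate $c_j$ in norm by $\sum_i\lambda_{ij}z_i$, where the
$z_i$ are non-zero central projections with sum $1$ and each
$(\lambda_{ij})_j$ is a probability vector. Apply the previous paragraph to the
polynomial $\sum_j\lambda_{ij}p_j$ and the tracial state
$\sigma(z_i\,\cdot\,)/\sigma(z_i)$. This gives $x_i\in\cX$ with
$$\sum_j\lambda_{ij}\,\sigma(z_i\,p_j(x_i))<\sigma(z_i)\gamma/2 .$$
The $p_j$ are bounded on $\cX$. So if the approximation of the $c_j$ is good
enough, then $\sum_{i,j}\tau_j(z_i\,p_j(x_i))<\gamma$. By \eqref{eq:patch},
this contradicts \eqref{eq:separate}.
\end{proof}

\begin{cor}\label{cor:family}
Suppose that $A$ is fibrewise McDuff. Let $k\ge2$, let $F\subset A$ be finite,
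and let $\ep>0$. Then there are order zero maps
$\varphi_1,\dots,\varphi_m\colon M_k\to A$, with $m$ a power of two, such that
$$\frac1m\sum_{l=1}^m\Big(\tau\big(1-\varphi_l(1)^2\big)+
\sum_{a\in F}\sum_{\alpha,\beta}
\big\|[\varphi_l(e_{\alpha\beta}),a]\big\|_2^2\Big)<\ep^2 .$$
\end{cor}

\begin{proof}
The expression in parentheses is $\tau(p(\varphi_l))$ for a polynomial $p$. If
$\tau$ is extremal, then $\pi_\tau(A)''$ contains unital copies of $M_k$ that
commute with $\pi_\tau(F)$ arbitrarily well in $2$-norm. Kaplansky's theorem
gives $\inf_\varphi\tau(p(\varphi))=0$, and Lemma~\ref{lem:average} applies.
\end{proof}

\noindent
Our second application corrects approximate orthogonality. Given a finite set
$F$ of unitaries in $A$ and $K>0$, define, for $x\in A_\sa$,
\begin{equation}\label{eq:L}
\begin{aligned}
L(x)&=x+K\sum_{a\in F}(2x-axa^*-a^*xa),\\
\|x\|_L^2&=\tau(xL(x))=\|x\|_2^2+K\sum_{a\in F}\|[x,a]\|_2^2 .
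\end{aligned}
\end{equation}
For each $\tau$, the form $\tau(xL(y))$ is a real semi-inner product on
$A_\sa$. The operator $L$ is invertible on $A_\sa$, since it differs from
$(1+2K|F|)\,\mathrm{id}$ by an operator of norm at most $2K|F|$.

\begin{cor}\label{cor:correct}
Let $z,w_1,\dots,w_d\in A_\sa$ and $\theta,\gamma>0$. Suppose that
$$|\tau(zL(w))|\le2\theta\|w\|_L+\gamma$$
for all $w$ in the convex hull of $\pm w_1,\dots,\pm w_d$. Then there is
$u\in A_\sa$ such that $\|u\|_L\le3\theta$ and
$|\tau((z-u)L(w_j))|\le3\gamma$ for all $j$.
\end{cor}

\begin{proof}
First fix $\tau$, and write $w_c=\sum_jc_jw_j$ for $c\in\R^d$. The functional
$c\mapsto\tau(zL(w_c))$ is dominated by the sum of the semi-norms
$2\theta\|w_c\|_L$ and $\gamma\sum_j|c_j|$. By the Hahn--Banach theorem it is a
sum of two functionals, each dominated by one of them. The first has the form
$c\mapsto\tau(uL(w_c))$, with $u$ in the span of the $w_j$ and
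$\|u\|_L\le2\theta$. Thus
$$\|u\|_L^2-5\theta^2<0,\qquad \pm\tau((z-u)L(w_j))-2\gamma<0 .$$
These inequalities persist in a neighbourhood of $\tau$. As $T(A)$ is compact,
one ball $\cX$ in $A_\sa$ contains a solution for each $\tau$. The left-hand
sides are traces of polynomials on $\cX$, and they are convex in $u$. Apply
Lemma~\ref{lem:average} with tolerance $\min(\gamma,\theta^2)$, and let $u$ be
the average of the resulting elements.
\end{proof}

\section{Orthogonal sums and property (SI)}\label{sec:sums}

\noindent
We begin with a quantitative form of \cite[Proposition~5.13]{KR}. It is
important that $c$ is not assumed to be almost central, and that the relation
$s^*x=0$ is exact.

\begin{lemma}\label{lem:move}
Suppose that $A$ has \SIo. For each finite set $F$ of unitaries in $A$ and each
$0<\ep<1$ there is $\delta>0$ with the following property. If $c\in A_\omega$
is a positive contraction with $\|c\|_{1,\omega}<\delta$, then there is a
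contraction $s\in A_\omega$ such that $\|[s,a]\|\le\ep$ for $a\in F$, and
$$s^*x=0,\qquad x^*s^*sx\ge(1-\ep)x^*x$$
for all $x\in A_\omega$ with $cx=x$.
\end{lemma}

\begin{proof}
We claim that there is $\delta>0$ such that each positive contraction $c\in A$
with $\sup_\tau\tau(c)<\delta$ admits a contraction $t\in A$ with
\begin{equation}\label{eq:move}
\max_{a\in F}\|[t,a]\|\le\ep/3,\qquad\|(1-t^*t)c\|\le\ep/3,\qquad
\|ct\|\le\ep/3 .
\end{equation}
Otherwise, counterexamples $c_n$ for $\delta=1/n$ define an element $c\in J_A$.
Choose a positive contraction $e\in J_A\cap F(A)$ with $ec=c$, and
$t\in F(A)$ with $t^*t=e$ and $et=0$. Then $(1-t^*t)c=0$ and $ct=cet=0$. A
contractive lift of $t$ solves \eqref{eq:move} for some $c_n$, which is a
contradiction.

By the claim, applied to a representing sequence, \eqref{eq:move} has a
contractive solution $t\in A_\omega$ for each $c$ as in the lemma. Put
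$s=(1-c)t$. Then $\|s-t\|\le\ep/3$, so $\|[s,a]\|\le\ep$ and
$\|(1-s^*s)c\|\le\ep$. If $cx=x$, then $s^*x=0$ and
$x^*(1-s^*s)x=x^*c(1-s^*s)cx\le\ep x^*x$.
\end{proof}

\noindent
In the next proposition, the constant $R$ does not depend on $\Omega$ or
$\gamma$. This will allow us to fix the length of a random walk before we
choose its steps.

\begin{prop}\label{prop:sums}
Suppose that $A$ has \SIo{} and is fibrewise McDuff. For each finite set $F$ of
unitaries in $A$ and each $0<\ep<1$ there is $R\ge1$ with the following
property. For each compact $\Omega\subset A$ and each $\gamma>0$ there are
$X,Y\in A$ such that, for $Z\in\{X,Y\}$, $a\in F$ and $w\in\Omega$:
\begin{itemize}
\item[(i)] $\|Z\|_2\le2$, \ $\|[Z,a]\|_2\le3\ep$, \ and \ $\|X\|_4\le R$;
\item[(ii)] $|\tau(Zw)|\le\gamma$ \ and \ $|\tau(Z^2w)|\le\gamma$;
\item[(iii)] $\tau(w)-2\ep\|w\|-\gamma\le\tau(Z^*Zw)\le\tau(w)+\gamma$, \
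if $w\ge0$;
\item[(iv)] $\|YX^*\|_2\le2$ \ and \ $\|XX^*-YY^*\|_2\le5$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\delta$ be as in Lemma~\ref{lem:move}, and put $\rho=4/\delta$ and
$R=(2\rho+4)^{1/4}$. In view of the bound $\|Z\|_2\le2$, we may halve $\gamma$
and replace $\Omega$ by the union of fine finite nets in $\Omega$ and in
$\Omega\cap A_+$. So assume that $\Omega$ is finite. We construct $X$ and $Y$
in $A_\omega$, satisfying all the inequalities with a uniform margin for all
limit traces. Suitable terms of their representing sequences will then satisfy
(i)--(iv).

Let $N$ be the number of words of length at most three, including the empty
word, in $2(|F|+|\Omega|+4)$ letters. Choose $k\ge2$ with $k>4N/\delta$, and
take $\varphi_1,\dots,\varphi_m$ from Corollary~\ref{cor:family}. Enumerate the
pairs $(l,\alpha)$, with $1\le l\le m$ and $\alpha\in\Z/k$, as
$i=1,\dots,mk$, and put
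$$u_i=m^{-1/2}\varphi_l(e_{\alpha\alpha}),\qquad
v_i=m^{-1/2}\varphi_l(e_{\alpha,\alpha+1}).$$
Then $v_iv_i^*=u_i^2$, \ $v_iu_i=0$, and
$d_\tau(u_i^2)=d_\tau(v_i^*v_i)\le1/k$. Put
$$Q_i=\sum_{j>i}u_j^2,\qquad Q_i'=\sum_{j>i}v_j^*v_j .$$
These are positive contractions, $Q_0=Q_0'=\frac1m\sum_l\varphi_l(1)^2$, and
$\tau(1-Q_0)\le\ep$.

We define contractions $s_i\in A_\omega$ inductively, together with
$$x_i=s_iu_i,\quad y_i=s_iv_i,\quad X_i=\sum_{j\le i}x_j,\quad
Y_i=\sum_{j\le i}y_j,$$
in such a way that $\|X_i\|_2\le1$. Suppose that this has been done up to
$i-1$. Let $\cD_i$ be the set of products of at most three elements of
$$F\cup\Omega\cup\{X_{i-1},Y_{i-1},Q_i,Q_i'\}$$
or their adjoints. It is self-adjoint, it contains $1$, and it has at most $N$
elements. Put
$$h=(X_{i-1}X_{i-1}^*-\rho)_++\sum_{d\in\cD_i}d(u_i^2+v_i^*v_i)d^* .$$
Lift $X_{i-1}$ and the elements $d$ to bounded sequences, and define a lift
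$(h_n)$ of $h$ by the same formula. Since $d_\tau$ is subadditive and
$d_\tau((b-\rho)_+)\le\tau(b)/\rho$ for $b\ge0$, we have
$$\lim_{n\to\omega}\sup_\tau d_\tau(h_n)\le\frac1\rho+\frac{2N}k<\delta .$$
The sequence $(\min(1,nh_n))_n$ therefore defines a positive contraction $c$
with $\|c\|_{1,\omega}<\delta$ and $ch=h$. Let $s_i$ be given by
Lemma~\ref{lem:move} for this $c$.

We have $cx=x$ whenever $xx^*\le h$. This applies to $du_i$ and $dv_i^*$ for
$d\in\cD_i$, so $u_ids_i=v_ids_i=0$ for all $d\in\cD_i$. Hence
\begin{equation}\label{eq:orth}
\tau(d\xi)=\tau(d\xi^*)=0,\qquad \xi d\xi'=0,
\qquad d\in\cD_i,\quad\xi,\xi'\in\{x_i,y_i\}.
\end{equation}
It also applies to $u_i$, to $v_i$, and to
$(X_{i-1}X_{i-1}^*-\rho)_+^{1/2}$. This gives
\begin{gather}
(1-\ep)u_i^2\le x_i^*x_i\le u_i^2,\qquad
(1-\ep)v_i^*v_i\le y_i^*y_i\le v_i^*v_i,\label{eq:right}\\
x_i^*X_{i-1}X_{i-1}^*x_i\le\rho\,x_i^*x_i .\label{eq:left}
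\end{gather}
In particular $\|X_i\|_2^2=\sum_{j\le i}\|x_j\|_2^2\le1$, so the induction
continues. Put $X=X_{mk}$ and $Y=Y_{mk}$.

Ad (ii) and (iii): By \eqref{eq:orth}, neither $\tau(X_iw)$ nor
$\tau(X_i^2w)$ depends on $i$, so both vanish. Moreover,
$\tau(X^*Xw)=\sum_i\tau(x_i^*x_iw)$. For $w\ge0$ this number lies between
$(1-\ep)\tau(Q_0w)\ge\tau(w)-2\ep\|w\|$ and $\tau(w)$, by \eqref{eq:right}. The
same arguments apply to $Y$.

For the remaining estimates we sum by parts, using that $Q_j\in\cD_j$:
\begin{align*}
\sum_i\|x_iX_{i-1}^*\|_2^2&\le\sum_i\tau(X_{i-1}^*X_{i-1}u_i^2)
=\sum_j\tau\big((X_j^*X_j-X_{j-1}^*X_{j-1})Q_j\big)\\
&=\sum_j\tau(x_j^*x_jQ_j)\le1 .
\end{align*}
The same computation works with $Y$ in place of $X$, and with $y_i$ and $Q_j'$
in place of $x_i$ and $Q_j$. Thus
\begin{equation}\label{eq:parts}
\sum_i\|\xi_iZ_{i-1}^*\|_2^2\le1,\qquad\xi\in\{x,y\},\quad Z\in\{X,Y\}.
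\end{equation}

Ad (i): By \eqref{eq:orth} and the choice of the $\varphi_l$,
$$\|[X,a]\|_2^2=\sum_i\|[x_i,a]\|_2^2
\le\sum_i\big(\ep\|u_i\|_2+\|[u_i,a]\|_2\big)^2\le4\ep^2 .$$
Likewise $\|[Y,a]\|_2\le2\ep$ and $\|Y\|_2\le1$. Next, expand
$\tau((X_iX_i^*)^2)$. By \eqref{eq:orth}, the terms with exactly one factor
$x_i$ or $x_i^*$ vanish, and so do those containing $x_iX_{i-1}^*x_i$ or its
adjoint, up to a cyclic permutation. What remains is
$$\|X_i\|_4^4=\|X_{i-1}\|_4^4+2\|x_iX_{i-1}^*\|_2^2
+2\tau(x_i^*X_{i-1}X_{i-1}^*x_i)+\|x_i\|_4^4 .$$
Now \eqref{eq:parts}, \eqref{eq:left} and $\|x_i\|\le1$ give
$\|X\|_4^4\le2\rho+3$.

Ad (iv): Since $y_ix_i^*=0$ and $x_ix_i^*=y_iy_i^*$, the $i$th increments of
the sequences $(Y_iX_i^*)_i$ and $(X_iX_i^*-Y_iY_i^*)_i$ are
$$y_iX_{i-1}^*+Y_{i-1}x_i^*\qquad\text{and}\qquad
2\re\big(x_iX_{i-1}^*-y_iY_{i-1}^*\big).$$
By \eqref{eq:orth}, each increment is orthogonal to the preceding term of its
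sequence, and the two summands of the first are orthogonal to each other. So
\eqref{eq:parts} gives $\|YX^*\|_2^2\le2$ and $\|XX^*-YY^*\|_2^2\le16$.
\end{proof}

\section{Uniform property $\Gamma$}\label{sec:gamma}

\noindent
\emph{Throughout this section, $A$ has \SIo{} and is fibrewise McDuff.} We have
no counterpart of Proposition~\ref{prop:sums}\,(iii) for $XX^*$. We get around
this by combining the bounded part of $Y$ with the absolute value of the large
part of $X$. Part (iv) of that proposition ensures that these two do not
cancel, and that they are not both small.

\begin{lemma}\label{lem:step}
For each $0<\theta<1$ there is $\Lambda\ge1$ such that the following holds.
Given a finite set $F$ of unitaries in $A$, a positive contraction $b\in A$,
and $\ep>0$, there is $R\ge1$ such that, for each compact $\Omega\subset A_\sa$
and each $\gamma>0$, some $z\in A_\sa$ with $\|z\|\le R$ satisfies:
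\begin{itemize}
\item[(i)] $\|z\|_2\le4$, and $\|[z,a]\|_2\le\ep$ for $a\in F$;
\item[(ii)] $\|zw\|_2\le2\Lambda\|w\|_2+\gamma$ for $w\in\Omega$;
\item[(iii)] $|\tau(zw)|\le\theta\|w\|_2+\gamma$ for $w\in\Omega$;
\item[(iv)] $\|zb\|_2^2\ge\frac18\tau(b^2)-\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda\ge16/\theta^2$. A second lower bound on $\Lambda$, again depending
only on $\theta$, will be imposed at the end. Enlarge $F$ so that $b$ is the
real part of one of its elements. Put $\eta=\min(\ep/9,1/\Lambda)$, let $R_0$
be the constant of Proposition~\ref{prop:sums} for $F$ and $\eta$, and put
$R=\Lambda+R_0^2/\eta$.

Let $\Omega$ and $\gamma$ be given. Put $\chi_\lambda(t)=(1-\lambda/|t|)_+$.
The set
$$\Omega'=\{b^2\}\cup\big\{w,\ w^2,\ \chi_\lambda(w)^2:
w\in\Omega,\ \lambda\ge\gamma/4\big\}$$
is compact. Choose $0<\gamma'\le\min(\gamma^2,1/\Lambda)$ such that
$\gamma'+2\sqrt{\gamma'}\,\|w\|\le\gamma/2$ for all $w\in\Omega$. Take $X$ and
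$Y$ from Proposition~\ref{prop:sums} for $\Omega'$ and $\gamma'$. With
$g(t)=(t-\Lambda)_+$, put
$$p=\re Y^{[\Lambda]},\qquad q=\min\big(g(|X|),R_0^2/\eta\big),\qquad
z=p+q .$$
Then $\|z\|\le R$, and
$\|g(|X|)-q\|_2\le\eta R_0^{-2}\|X\|_4^2\le\eta$.

Ad (i) and (ii): We have $\|z\|_2\le\|Y\|_2+\|X\|_2\le4$, and
$\|[z,a]\|_2\le6\sqrt2\,\eta\le\ep$ by \eqref{eq:lip2}. Further,
$\|pw\|_2\le\Lambda\|w\|_2$ and
$\|qw\|_2^2\le\tau(X^*Xw^2)\le\|w\|_2^2+\gamma^2$.

Ad (iii): Let $r$ be either $q$ or $Y-Y^{[\Lambda]}$. Then $r^*r$ is dominated
by $X^*X$ or by $Y^*Y$, and $\|r\|_1\le1/\Lambda$, because
$g(t)\le t^2/(4\Lambda)$. Note that $\|w-\chi_\lambda(w)w\|\le\lambda$ and
$\chi_\lambda(t)\le|t|/\lambda$. For $\lambda\ge\gamma/4$,
Proposition~\ref{prop:sums}\,(iii) therefore gives
$$|\tau(rw)|\le\frac\lambda\Lambda+\|r\chi_\lambda(w)\|_2\|w\|_2
\le\frac\lambda\Lambda+
\Big(\frac{\|w\|_2}\lambda+\sqrt{\gamma'}\Big)\|w\|_2 .$$
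For a given $\tau$, take $\lambda=\Lambda^{1/2}\|w\|_2+\gamma/4$. The
right-hand side is then at most
$2\Lambda^{-1/2}\|w\|_2+\gamma/4+\sqrt{\gamma'}\,\|w\|$. Since
$$\tau(zw)=\re\tau(Yw)-\re\tau\big((Y-Y^{[\Lambda]})w\big)+\tau(qw)$$
and $|\tau(Yw)|\le\gamma'$, we obtain (iii).

Ad (iv): Write $O(1/\Lambda)$ for a number bounded by an absolute constant
times $1/\Lambda$, and $\approx$ for equality up to such a number. By
\eqref{eq:lip2}, the commutators of $b$ with $q$, with $X-X^{[\Lambda]}$ and
with $Y-Y^{[\Lambda]}$ have $2$-norm $O(1/\Lambda)$.

We have $d_\tau(q)\le4/\Lambda^2$ and
$\|Y^{[\Lambda]}q\|_2^2\le\tau(|Y|^2|X|^2)=\|YX^*\|_2^2\le4$. The
Cauchy--Schwarz inequality, with the support projection of $\pi_\tau(q)$, gives
$\|Y^{[\Lambda]}q\|_1\le4/\Lambda$. Hence
$$2\tau(bqpb)=\tau(Y^{[\Lambda]}b^2q)+\overline{\tau(Y^{[\Lambda]}qb^2)}
\approx0,$$
and so
\begin{equation}\label{eq:nocancel}
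\|zb\|_2^2\approx\|pb\|_2^2+\|qb\|_2^2 .
\end{equation}
The function $t\mapsto g(\sqrt t)$ has Lipschitz constant $1/(2\Lambda)$. So
\eqref{eq:lip} and Proposition~\ref{prop:sums}\,(iv) give
$\|g(|Y^*|)-g(|X^*|)\|_2\le5/(2\Lambda)$. It follows that
\begin{align*}
\|(Y-Y^{[\Lambda]})b\|_2&\approx\|b(Y-Y^{[\Lambda]})\|_2
=\|g(|Y^*|)b\|_2\approx\|g(|X^*|)b\|_2\\
&=\|b(X-X^{[\Lambda]})\|_2\approx\|(X-X^{[\Lambda]})b\|_2
\approx\|qb\|_2 .
\end{align*}
Thus $\|(\re Y)b\|_2\le\|pb\|_2+\|qb\|_2+O(1/\Lambda)$, and
\eqref{eq:nocancel} yields $\|(\re Y)b\|_2^2\le2\|zb\|_2^2+O(1/\Lambda)$. On
the other hand, parts (ii) and (iii) of Proposition~\ref{prop:sums} give
$$4\|(\re Y)b\|_2^2\ge\tau(Y^*Yb^2)+2\re\tau(Y^2b^2)
\ge\tau(b^2)-O(1/\Lambda).$$
This proves (iv), once $\Lambda\theta$ exceeds an absolute constant.
\end{proof}

\noindent
The bound $R$ in Lemma~\ref{lem:step} may grow as $z$ becomes more central, so
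these elements do not define anything in $A^\omega$. We now add many of them.
The point of the next proposition is that $\kappa$ depends only on $\theta$.

\begin{prop}\label{prop:walk}
For each $0<\theta<1$ there is $0<\kappa<1$ with the following property. For
each finite set $G$ of contractions in $A$, each positive contraction $b\in A$,
and each $\ep>0$, there is a self-adjoint contraction $h\in A$ such that
$$\|[h,a]\|_2\le\ep,\qquad|\tau(ha)|\le\theta\kappa,\qquad
\tau(b^2h^2)\ge\kappa\big(\tau(b^2)-\theta\big)$$
for all $a\in G$.
\end{prop}

\begin{proof}
Put $\theta_0=\theta/1000$, let $\Lambda$ be given by Lemma~\ref{lem:step} for
$\theta_0$, and put
$$M=20\Lambda/\theta_0,\qquad\kappa=1/(32M^2).$$
Choose a finite self-adjoint set $F$ of unitaries such that each element of $G$
has the form $\re a+i\re a'$ with $a,a'\in F$. It suffices to prove the first
two estimates for $a\in F$, with the bounds halved. Define $L$ by \eqref{eq:L},
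with $K=25/\ep^2$, and choose $\ep_0>0$ with $K|F|\ep_0^2\le\theta_0^2$. Let
$R$ be given by Lemma~\ref{lem:step} for $F$, $b$ and $\ep_0$. Fix an integer
$n\ge R^2$ and put $t=n^{-1/2}$. Finally, let $\gamma>0$ be small. How small
will depend only on $n$, $M$ and $\theta_0$.

We construct self-adjoint elements $W_0=0,W_1,\dots,W_n$ of $A$. Given $W_l$,
put
$$r_l=W_l-W_l^{[M]},\qquad f=(1-|W_l|/M)_+^{1/2}.$$
Let $y_1,\dots,y_d$ be the elements
$$L(W_l),\qquad b^2W_l+W_lb^2,\qquad r_l,\qquad \re a,\ \im a\quad(a\in F).$$
Let $\Omega$ consist of $1-f$ and the convex hull of the elements
$\pm L^{-1}(y_j)$, and take $z$ from Lemma~\ref{lem:step} for $\Omega$ and
$\gamma$. For $w\in\Omega$, parts (i) and (iii) of that lemma give
$$|\tau(zL(w))|\le|\tau(zw)|+K\sum_{a\in F}\|[z,a]\|_2\|[w,a]\|_2
\le2\theta_0\|w\|_L+\gamma .$$
By Corollary~\ref{cor:correct} there is $x\in A_\sa$ with
\begin{equation}\label{eq:increment}
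\|x-z\|_L\le3\theta_0,\qquad|\tau(xy_j)|\le3\gamma\quad(1\le j\le d).
\end{equation}
Put $W_{l+1}=W_l+tx$.

We have $\|x\|_L\le4+4\theta_0$, and
$\|xb\|_2^2\ge\|zb\|_2^2-24\theta_0\ge\frac18\tau(b^2)-25\theta_0$. Expanding
squares and using \eqref{eq:increment}, we find
\begin{align*}
\|W_{l+1}\|_L^2&\le\|W_l\|_L^2+6\gamma+17/n,\\
\|W_{l+1}b\|_2^2&\ge\|W_lb\|_2^2-3\gamma+
\big(\tfrac18\tau(b^2)-25\theta_0\big)/n .
\end{align*}
For small $\gamma$ it follows that, for all $l\le n$ and $a\in F$,
\begin{equation}\label{eq:walk}
\|W_l\|_L\le5,\qquad\|W_nb\|_2^2\ge\tfrac18\tau(b^2)-26\theta_0,\qquad
|\tau(W_na)|\le6n\gamma .
\end{equation}

We show next that $W_n$ is close to its truncation. Since $t\|z\|\le1\le M$, we
have $\pm tfzf\le Mf^2=M-|W_l^{[M]}|$. So $W'=W_l^{[M]}+tfzf$ has norm at most
$M$. The $1$-Lipschitz function $s\mapsto s-s^{[M]}$ sends $W'$ to $0$ and
$W_{l+1}$ to $r_{l+1}$. By \eqref{eq:lip}, \eqref{eq:increment} and $r_lf=0$,
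$$\|r_{l+1}\|_2^2\le\|r_l+t(x-fzf)\|_2^2
\le\|r_l\|_2^2+6\gamma+\|x-fzf\|_2^2/n .$$
As $0\le1-f\le|W_l|/M$, Lemma~\ref{lem:step}\,(ii) and \eqref{eq:walk} give
$$\|x-fzf\|_2\le3\theta_0+2\|z(1-f)\|_2
\le3\theta_0+20\Lambda/M+2\gamma=4\theta_0+2\gamma .$$
Hence $\|r_n\|_2\le5\theta_0$ for small $\gamma$.

Put $h=W_n^{[2M]}/(2M)$ and $r=W_n-2Mh$. Then $|r|\le|r_n|$ and
$|r|\le r_n^2/(4M)$, so
$$\|r\|_2\le5\theta_0,\qquad\|r\|_1\le25\theta_0^2/(4M).$$
Combine this with \eqref{eq:walk} and \eqref{eq:lip}. For $a\in F$ and small
$\gamma$ we get
\begin{align*}
\|[h,a]\|_2&\le\tfrac12\|[W_n,a]\|_2\le\tfrac52K^{-1/2}=\ep/2,\\
|\tau(ha)|&\le(\|r\|_1+6n\gamma)/(2M)\le4\theta_0^2/M^2\le\theta\kappa/2,\\
4M^2\tau(b^2h^2)&\ge\|W_nb\|_2^2-50\theta_0\ge\tfrac18\tau(b^2)-76\theta_0 .
\end{align*}
The last line says that $\tau(b^2h^2)\ge\kappa(\tau(b^2)-608\theta_0)$.
\end{proof}

\noindent
When $B$ is the image of $A$, the conclusion below is uniform property
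$\Gamma$, as introduced in \cite{CETWW}, for powers of two.

\begin{prop}\label{prop:gamma}
Let $B$ be a separable unital sub-\Cs{} of $A^\omega$, and let $m$ be a power
of two. Then there are projections $p_1,\dots,p_m\in A^\omega\cap B'$ with sum
$1$ such that $\tau(p_ly)=\tau(y)/m$ for all $l$ and all $y\in B$.
\end{prop}

\begin{proof}
Let $0<\theta<1$, and let $\kappa$ be as in Proposition~\ref{prop:walk}. We
define self-adjoint contractions $P_0=0,P_1,P_2,\dots$ in $A^\omega\cap B'$.
Given $P_l$, put $b_l=1-P_l^2$ and $B_l=C^*(B,P_l)$. Lift $b_l$ and a dense
sequence in the unit ball of $B_l$, and apply Proposition~\ref{prop:walk} in
the $j$th coordinate to the first $j$ lifts, with $\ep=1/j$. This gives a
self-adjoint contraction $h_l\in A^\omega\cap B_l'$ such that
$$|\tau(h_ly)|\le\theta\kappa\|y\|\quad(y\in B_l),\qquad
\tau(b_l^2h_l^2)\ge\kappa\big(\tau(b_l^2)-\theta\big).$$
Put $P_{l+1}=P_l+\frac12b_lh_l$. This is a contraction, because $P_l$ and $h_l$
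commute and $|s|+\frac12(1-s^2)\le1$ on $[-1,1]$.

Fix a limit trace $\tau$ and put $\beta_l=\tau(b_l)\in[0,1]$. Expanding
$P_{l+1}^2$ and using $\tau(b_l^2)\ge\beta_l^2$, we get
$$\beta_{l+1}\le\beta_l-\tfrac14\kappa(\beta_l^2-5\theta).$$
Let $n=\lceil4/(\kappa\sqrt\theta)\rceil$, so that
$n\kappa\le5/\sqrt\theta$. Summing over $l<n$, we see that
$\beta_l^2\le5\theta+\sqrt\theta$ for some $l<n$. Each later step increases
$\beta_l$ by at most $5\theta\kappa/4$. Therefore
$$\tau(1-P_n^2)\le(5\theta+\sqrt\theta)^{1/2}+7\sqrt\theta .$$
Moreover, $|\tau(P_ny)|\le\frac12n\theta\kappa\|y\|\le3\sqrt\theta\,\|y\|$ for
$y\in B$. Neither $n$ nor these bounds depend on $\tau$.

As $\theta$ is arbitrary, the $\ep$-test gives a self-adjoint contraction
$P\in A^\omega\cap B'$ such that $\tau(1-P^2)=0$ and $\tau(Py)=0$ for all
$y\in B$ and all limit traces. Then $P^2=1$, and the projections
$\frac12(1\pm P)$ settle the case $m=2$. For larger $m$, adjoin $P$ to $B$ and
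repeat.
\end{proof}

\section{The main result}\label{sec:main}

\begin{prop}\label{prop:mcduff}
If $A$ has \SIo{} and is fibrewise McDuff, then there is a unital \sh{}
$M_2\to F(A)/(J_A\cap F(A))$.
\end{prop}

\begin{proof}
Let $F\subset A$ be finite and let $\ep>0$. Take
$\varphi_1,\dots,\varphi_m\colon M_2\to A$ from Corollary~\ref{cor:family}, and
take $p_1,\dots,p_m$ from Proposition~\ref{prop:gamma}, with $B$ the image of
$A$. Then $\varphi=\sum_lp_l\varphi_l$ is an order zero map
$M_2\to A^\omega$. As $\tau(p_ly)=\tau(y)/m$ for $y\in A$, we have
$$\tau\big(1-\varphi(1)^2\big)+\sum_{a\in F}\sum_{\alpha,\beta}
\big\|[\varphi(e_{\alpha\beta}),a]\big\|_2^2<\ep^2 .$$
The map $\varphi$ lifts to a sequence of order zero maps $M_2\to A$. By the
$\ep$-test there is an order zero map $M_2\to A^\omega\cap A'$ that sends $1$
to $1$. Such a map is a \sh, and $A^\omega\cap A'=F(A)/(J_A\cap F(A))$.
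\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be a unital separable \Cs{} with $T(A)\ne\emptyset$ and with property
\textup{(SI)}. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\pi_\tau(A)''$ is a McDuff II$_1$-factor for each
$\tau\in\partial T(A)$.
\item[(ii)] There is a unital \sh{} $M_2\to F(A)/(J_A\cap F(A))$.
\item[(iii)] $A\cong A\otimes\cZ$.
\end{itemize}
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii) is Proposition~\ref{prop:mcduff}.

(ii) $\Rightarrow$ (iii). We recall the argument of \cite{MS} and
\cite[Proposition~5.12]{KR}, to show that it does not use simplicity. Lift the
\sh{} to an order zero map $\psi\colon M_2\to F(A)$. Then $e=1-\psi(1)$ belongs
to $J_A$, and $f=\psi(e_{11})$ satisfies $\|1-f^n\|_{2,\omega}=2^{-1/2}$ for
all $n$. By (SI) there is $s\in F(A)$ with
$$s^*s=1-\psi(1),\qquad\psi(e_{11})s=s .$$
In any unital \Cs, these relations yield a unital \sh{} from the dimension drop
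algebra $I(2,3)$, by \cite[Proposition~5.1]{RW}. By
\cite[Corollary~1.13]{Kir}, a unital \sh{} $I(2,3)\to F(A)$ gives one from the
infinite tensor power of $I(2,3)$, and this tensor power contains $\cZ$
unitally, \cite{DT}. So $\cZ$ embeds unitally into $F(A)$. As $A$ is separable,
it is $\cZ$-stable.

(iii) $\Rightarrow$ (i). Each tracial state on $A\otimes\cZ$ is the product of
some $\sigma\in T(A)$ with the unique trace of $\cZ$, and it generates
$\pi_\sigma(A)''\,\overline\otimes\,\cR$. If this is a factor, then it is a
McDuff II$_1$-factor.
\end{proof}

\noindent
If $A$ is simple and non-elementary, then every extremal trace generates a
II$_1$-factor. So Theorem~\ref{thm:main} shows that conditions (iii) and (iv)
can be deleted from \cite[Theorem~7.8]{KR}.

The full property (SI) was used only for (ii) $\Rightarrow$ (iii). The recent
preprint \cite{OA3} answers a question from \cite{KR2} by proving that a unital
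separable \Cs{} is $\cZ$-stable if and only if its central sequence algebra has
no characters. With that result, which we use nowhere else, the hypothesis can
be weakened further.

\begin{cor}\label{cor:weak}
Theorem~\ref{thm:main} remains true with \SIo{} in place of \textup{(SI)}.
\end{cor}

\begin{proof}
Assume (ii), and let $\chi$ be a character of $F(A)$. If $e$ and $s$ are as in
the definition of \SIo, then $\chi(e)=|\chi(s)|^2$ and $\chi(e)\chi(s)=0$, so
$\chi(e)=0$. Thus $\chi$ factors through $F(A)/(J_A\cap F(A))$, which is
impossible by (ii). Now apply \cite{OA3}.
\end{proof}

\noindent
For nuclear \Cs s without finite dimensional representations, condition (i)
holds by Connes' theorem, \cite{Connes}. In particular we recover the unital
stably finite case of the theorem in \cite{EHSSTW,Thiel,OA1,OA2}, in the form
of \cite[Corollary~7.9]{KR}. Local weak comparison is defined in
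\cite[Definition~2.1]{KR}.

\begin{cor}
For a unital, separable, simple, nuclear, stably finite, non-elementary \Cs,
local weak comparison, strict comparison and $\cZ$-stability are equivalent.
\end{cor}

\begin{proof}
Local weak comparison implies (SI), by \cite[Corollary~5.11]{KR}, and hence
$\cZ$-stability, by Theorem~\ref{thm:main}. The latter implies strict
comparison, \cite{Ror}, which implies local weak comparison.
\end{proof}

\section{The role of property (SI)}\label{sec:role}

\noindent
Kirchberg and R{\o}rdam ask, after \cite[Theorem~7.8]{KR}, whether
$\cZ$-stability implies (SI) for separable, simple, unital, exact \Cs s. It
does not. The argument is a tracial version of Kirchberg's observation in
\cite{Kir} that simplicity of $F(A)$ forces nuclearity.

\begin{prop}\label{prop:nuclear}
Suppose that $A$ has \SIo{} and a unique tracial state $\tau$, and that
$\pi_\tau(A)''\cong\cR$. Then $A$ is nuclear. Consequently, there is a unital,
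separable, simple, exact, $\cZ$-stable \Cs{} with a unique trace that does not
have \textup{(SI)}.
\end{prop}

\begin{proof}
Compose the conditional expectations onto an increasing generating sequence of
matrix subalgebras of $\cR$ with order zero maps into $A$ that approximate
their inclusions. This gives completely positive contractions
$\Phi_n\colon A\to A$ that factor through matrix algebras and satisfy
$\|\Phi_n(a)-a\|_2\to0$. Let $\Phi\colon A\to A_\omega$ be the induced map.
Choose a positive contraction $e\in J_A\cap F(A)$ that acts as a unit on all
the elements $\Phi(a)-a$, and $s\in F(A)$ with $s^*s=e$ and $es=0$. Then
$$(1-e)^{1/2}\Phi(a)(1-e)^{1/2}+s^*\Phi(a)s=(1-e)a+ea=a,\qquad a\in A .$$
Lifting $e$ and $s$, we see that $\mathrm{id}_A$ is a point-norm limit of
completely positive maps that factor through matrix algebras.

By \cite{Dad}, the CAR algebra contains a unital, simple, non-nuclear sub-\Cs{}
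$D$ with a unique trace. The algebra $D\otimes\cZ$ is simple, exact and
non-nuclear. Its unique trace generates a II$_1$-subfactor of $\cR$, hence a
copy of $\cR$. So $D\otimes\cZ$ does not have \SIo.
\end{proof}

\noindent
Both (SI) and $\cZ$-stability imply that $J_A\cap F(A)$ has no characters. One
might therefore hope that this condition could replace (SI) in
Theorem~\ref{thm:main}, which would give a characterization of $\cZ$-stability
with no standing hypothesis. We show that it cannot. Like the examples of
Hirshberg, R{\o}rdam and Winter, \cite{HRW}, ours is a field of CAR algebras.
Its base space is cut out by a diagonal argument of the kind used by Rubin,
Schori and Walsh, \cite{RSW}.

\begin{prop}\label{prop:example}
There is a unital, separable, nuclear \Cs{} $A$ with $T(A)\ne\emptyset$ such
that $A$ is fibrewise McDuff and $J_A\cap F(A)$ has no characters, but $A$ is
not $\cZ$-stable.
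\end{prop}

\begin{proof}
Let $G=(\Z/2)^2$ act on $M_2$ by conjugation with the Pauli matrices, and let
$H=\prod_{j\ge1}G$ act on $U=\bigotimes_{j\ge1}M_2$. Let $E_j$ be the trace
preserving conditional expectation of $U$ onto the product $U_j$ of the first
$j$ factors, and put $V_j=(E_j-E_{j-1})(U_\sa)$. Then $V_j$ is a finite sum of
real characters of $H$, each of which is non-trivial on the $j$th copy of $G$
and trivial on all later copies.

Let $G$ act on $X_j=S^{d_j}\times S^{d_j}$ by the two antipodal maps. We choose
the dimensions inductively, starting with $m_0=0$. Put
$d_j=(m_{j-1}+1)\dim V_j$. Then embed $X_j/G$ into some $\R^{m_j}$, and rescale
so that the covering $X_j\to X_j/G$ is trivial over the intersection of $X_j/G$
with any cube of side $1$. Let $u_{j,1},\dots,u_{j,m_j}$ be the coordinates,
viewed as $H$-invariant functions on $X=\prod_jX_j$.

We need a Borsuk--Ulam theorem, cf.\ \cite{FH}: \emph{any continuous
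equivariant maps $X\to V_j^{m_{j-1}+1}$, $j\ge1$, have a common zero.} By
compactness it suffices to consider $j\le n$, and we may freeze the coordinates
beyond $n$. The maps then form a section of a sum of line bundles over
$\prod_{j\le n}X_j/G$. The mod $2$ cohomology of this space is the polynomial
ring in classes $\alpha_j,\beta_j$ of degree one, modulo $\alpha_j^{d_j+1}$ and
$\beta_j^{d_j+1}$. The top Stiefel--Whitney class of the bundle is a product of
non-zero linear forms, exactly $d_j$ of which have $\alpha_j$ or $\beta_j$ as
their last variable. Order the monomials lexicographically, giving priority to
later variables. The leading monomial of the product has degree $d_j$ in
$(\alpha_j,\beta_j)$ for each $j$. So the class is non-zero, and the section
has a zero.

Choose non-zero continuous $1$-periodic functions $g_1,g_2,\dots$ on $\R$ with
disjoint supports, and points $t_k$ with $g_k(t_k)\ne0$. For $j\ge1$, let
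$(\psi_{j,k})_k$ be a dense sequence in the space of continuous equivariant
maps $X\to V_{j+1}$. With constants $c_{j,k}>0$ small enough for uniform
convergence, put
$$\sigma_{j,i}=\sum_kc_{j,k}\,(g_k\circ u_{j,i})\,\psi_{j,k},
\qquad1\le i\le m_j .$$
Let $Y$ be the common zero set of all the $\sigma_{j,i}$, which is non-empty
and invariant. Let $A$ be the \Cs{} of continuous equivariant maps $Y\to U$. It
is nuclear, being the fixed point algebra of a compact group acting on
$C(Y,U)$. Since $H$ acts freely on $Y$, it is a $C(Y/H)$-algebra with all
fibres isomorphic to $U$. So $A$ has tracial states, and each extremal one
generates $\cR$.

For $a\in A_\sa$, put $a_j=(E_j-E_{j-1})\circ a\colon Y\to V_j$. By Tietze's
theorem and averaging, each $a_j$ extends to an equivariant map on $X$. The
extensions and the $\sigma_{j,i}$ have a common zero, so $a$ takes a scalar
value at some point of $Y$. As $\cZ$ is simple, a unital copy of $\cZ$ in $A$
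would contain a self-adjoint element with no scalar value. Hence $A$ is not
$\cZ$-stable.

We claim that if $a\in A_\sa$, and if $f\colon Y\to[0,1]$ is a continuous
invariant function on whose support $C$ the map $a_{j+1}$ has no zero, then
there is an order zero map $\varphi\colon M_2\to A$, with values in the $j$th
tensor factor, such that $\varphi(1)=f$. Indeed, some $\psi_{j,k}$ has no zero
on $C$. Since $\sigma_{j,i}$ vanishes on $C$, no $u_{j,i}$ takes a value in
$t_k+\Z$ there. So $C$ splits into finitely many relatively clopen invariant
sets, each lying over a cube of side $1$. The trivializations of the covering
give a continuous map $\mu\colon C\to G$ with $\mu(h\cdot y)=h_j\mu(y)$ for
$h\in H$. Let $\varphi(x)(y)$ be $f(y)\,(\mu(y)\cdot x)$, placed in the $j$th
factor. This proves the claim.

Now let $e\in A$ be a positive contraction with $\sup_\tau\tau(e)<4^{-N}$,
where $N\ge1$. If $\|e(y)\|\ge2^{-N}$, then $e(y)\notin U_N$, so
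$e_{j+1}(y)\ne0$ for some $j\ge N$. A partition of unity and the claim give
finitely many order zero maps $\varphi_j\colon M_2\to A$, $j\ge N$, with
commuting images, such that the function $\sum_j\varphi_j(1)$ is at most $1$
and equals $1$ wherever $\|e(y)\|\ge2^{-N}$. By \cite[Lemma~7.6\,(i)]{KR}, the
\Cs{} generated by their images receives an order zero map $\varphi$ from $M_2$
with $\varphi(1)=\sum_j\varphi_j(1)$. Then $\|(1-\varphi(1))e\|\le2^{-N}$, and
$\varphi$ commutes with all elements of $A$ that take values in $U_{N-1}$.

As $N$ varies, such elements are dense in $A$. It follows that each positive
contraction $e\in J_A$ admits an order zero map $\varphi\colon M_2\to F(A)$
with $\varphi(1)e=e$. A character of $J_A\cap F(A)$ would extend to a character
of $F(A)$. This vanishes on $\varphi(M_2)$, and hence on $e$, for every
positive contraction $e\in J_A\cap F(A)$. So there is no such character.
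\end{proof}

\noindent
The \Cs{} in Proposition~\ref{prop:example} is not simple. We do not know
whether there is a simple example.

\begin{thebibliography}{99}

\bibitem{CETW} J.~Castillejos, S.~Evington, A.~Tikuisis and S.~White,
\emph{Uniform property $\Gamma$}, Int. Math. Res. Not. (2022), 9864--9908.

\bibitem{CETWW} J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White and
W.~Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math.
\textbf{224} (2021), 245--290.

\bibitem{Connes} A.~Connes, \emph{Classification of injective factors}, Ann. of
Math. \textbf{104} (1976), 73--115.

\bibitem{Dad} M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer.
J. Math. \textbf{122} (2000), 581--597.

\bibitem{DT} M.~Dadarlat and A.~S.~Toms, \emph{$\cZ$-stability and infinite
tensor powers of $C^*$-algebras}, Adv. Math. \textbf{220} (2009), 341--366.

\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis and
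S.~White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{FH} E.~Fadell and S.~Husseini, \emph{An ideal-valued cohomological
index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems},
Ergodic Theory Dynam. Systems \textbf{8}$^*$ (1988), 73--85.

\bibitem{HKW} I.~Hirshberg, E.~Kirchberg and S.~White, \emph{Decomposable
approximations of nuclear $C^*$-algebras}, Adv. Math. \textbf{230} (2012),
1029--1039.

\bibitem{HRW} I.~Hirshberg, M.~R{\o}rdam and W.~Winter,
\emph{$C_0(X)$-algebras, stability and strongly self-absorbing
$C^*$-algebras}, Math. Ann. \textbf{339} (2007), 695--732.

\bibitem{Kir} E.~Kirchberg, \emph{Central sequences in $C^*$-algebras and
strongly purely infinite algebras}, Operator Algebras: The Abel Symposium 2004,
Springer, 2006, 175--231.

\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Central sequence
$C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine
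Angew. Math. \textbf{695} (2014), 175--214.

\bibitem{KR2} E.~Kirchberg and M.~R{\o}rdam, \emph{When central sequence
$C^*$-algebras have characters}, Internat. J. Math. \textbf{26} (2015),
1550049.

\bibitem{Lin} H.~Lin, \emph{Tracial approximation and $\cZ$-stability},
arXiv:2205.04013.

\bibitem{Loring} T.~A.~Loring, \emph{Lifting solutions to perturbing problems
in $C^*$-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

\bibitem{MS} H.~Matui and Y.~Sato, \emph{Strict comparison and
$\cZ$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012),
179--196.

\bibitem{OA1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, \emph{Tracial projection methods and uniform property
Gamma}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OA3} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion},
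preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Popa} S.~Popa, \emph{A short proof of ``injectivity implies
hyperfiniteness'' for finite von Neumann algebras}, J. Operator Theory
\textbf{16} (1986), 261--272.

\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of
$\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004),
1065--1084.

\bibitem{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra
revisited}, J. Reine Angew. Math. \textbf{642} (2010), 129--155.

\bibitem{RSW} L.~R.~Rubin, R.~M.~Schori and J.~J.~Walsh, \emph{New
dimension-theory techniques for constructing infinite-dimensional examples},
General Topology Appl. \textbf{10} (1979), 93--102.

\bibitem{Sato} Y.~Sato, \emph{Trace spaces of simple nuclear $C^*$-algebras
with finite-dimensional extreme boundary}, arXiv:1209.3000.

\bibitem{Thiel} H.~Thiel, \emph{Ranks of operators and pureness of
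$C^*$-algebras}, arXiv:2610.06761.

\bibitem{Toms} A.~S.~Toms, \emph{Schubert calculus and uniform property
$\Gamma$}, arXiv:2606.12188.

\bibitem{TWW} A.~S.~Toms, S.~White and W.~Winter, \emph{$\cZ$-stability and
finite-dimensional tracial boundaries}, Int. Math. Res. Not. (2015),
2702--2727.

\bibitem{Zhang} W.~Zhang, \emph{Tracial state space with non-compact extreme
boundary}, J. Funct. Anal. \textbf{267} (2014), 2884--2906.

\end{thebibliography}

\end{document}
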